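\documentclass[12pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\eP}{{\mathfrak P}}
\newcommand{\eF}{{\mathfrak F}}
\newcommand{\eM}{{\mathfrak M}}

\begin{document}

\title[Counting polynomials of bounded measure]
{A Note on Counting Nonreciprocal Polynomials\\[4pt] of Bounded Mahler Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Triangular transformations of the Taylor coefficients of generalized Schur functions are used to count integer polynomials. It is shown that, up to sign, at most $T(2D+3)^{16T^4}$ irreducible nonreciprocal polynomials have degree at most $D$ and Mahler measure at most $T$; the bound of Dubickas and Konyagin is exponential in $D$. The exact order of growth is found for all $T$ outside a discrete set, and a question of Boyd on polynomials in many variables is answered in the nonreciprocal case. A trigonometric moment problem is then used to count the monic expanding polynomials of degree $d$ with constant term $\pm2$, which describe two-digit self-affine attractors. Their number has minimal and average order $d^2$ and maximal order $d^2\log\log d$.
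\end{abstract}

\maketitle

\section{Introduction}

Let $R_n$ be the ring of Laurent polynomials in $n$ variables with integer coefficients. The {\bf Mahler measure} $M(F)$ of a nonzero $F\in R_n$ is the geometric mean of $|F|$ on the torus $\T^n$. It is multiplicative and at least $1$, and for $P(z)=q\prod(z-\alpha)$ it equals $|q|\prod\max(1,|\alpha|)$. Put $\check F(x)=F(x_1^{-1},\dots,x_n^{-1})$. We call $F$ {\bf reciprocal} if $\check F/F$ is a monomial up to sign. The {\bf dimension} of $F$ is the dimension of its Newton polytope. For a polynomial $P(z)$ of degree $d$ with $P(0)\ne0$, we write $P^*(z)=z^dP(1/z)$.

Let $\eP(T,D)$ be the set of irreducible nonreciprocal polynomials in $\Z[z]$ with positive leading coefficient, degree at most $D$, and measure at most $T$, and let $N(T,D)$ be its cardinality. Thus $N(T,D)$ counts nonreciprocal algebraic numbers up to conjugacy. Counting by measure is well understood when the degree is fixed and $T\to\infty$ \cite{CV}. Our concern is the opposite case. By a theorem of Smyth \cite{Smyth71}, $N(T,D)=0$ for $T<\theta_0=M(z^3-z-1)=1.3247\ldots$. For larger $T$, the best published estimate that we know is that of Dubickas and Konyagin \cite{DK}. It applies to all integer polynomials and gives $T^{(1+o(1))D}$. Dubickas \cite{Dub} obtained a bound $\exp(O(D^{2/3}\log^{4/3}D))$ for polynomials whose measure is a given integer. The known lower bounds for $N(T,D)$ are powers of $D$. The following familiar example shows that the power must increase with $T$; see \cite{Dub} for a stronger version.

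\begin{proposition}\label{P:example}
If $p$ is a prime, then $N(p,D)\ge\binom{D}{p-1}$.
\end{proposition}

\begin{proof}
Let $P(z)=p+z^{a_1}+\dots+z^{a_{p-1}}$, where $0<a_1<\dots<a_{p-1}\le D$. This polynomial has no zero in the closed unit disk, so it is nonreciprocal and $M(P)=p$. The constant term of any nonconstant factor has modulus greater than $1$. Since $p$ is prime, $P$ is irreducible.
\end{proof}

We shall see that polynomial growth is the truth. The quotient $P/P^*$ belongs to a generalized Schur class ${\bf S}_\kappa$, where $\kappa$ is the number of its poles in the disk. Its arithmetic use goes back to Salem \cite{Salem}, and Smyth \cite{Smyth71} used its representation as a quotient of two Blaschke products. In our problem $\kappa$ is unbounded. Our approach resembles the treatment of coefficient problems in ${\bf S}_\kappa$ by Alpay, Constantinescu, Dijksma, and Rovnyak \cite[Theorems 3.1 and 3.5]{ACDR}. They transform coefficient matrices by triangular Toeplitz matrices with unit diagonal, which preserves ranks and determinants for every $\kappa$, and they convert the Carath\'eodory--Fej\'er problem into a trigonometric moment problem in this way. We apply such transformations with integers on one side and vectors of bounded norm on the other.

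In Section~\ref{S:factor} we prove that $N(T,D)\le T(2D+3)^{16T^4}$ (Theorem~\ref{T:count}). We also show that $P$ and $P^*$ satisfy a linear relation whose length is bounded in terms of $M(P)$. In Section~\ref{S:growth} this relation is used to show that $N(T,D)$ has exact order $D^{k(T)}$ for all $T>\theta_0$ outside a discrete set (Theorem~\ref{T:order}). Here $k(T)$ is the largest dimension of an irreducible nonreciprocal polynomial of measure at most $T$.

In Section~\ref{S:moment} we pass to the moment problem and determine the growth of the number of expanding polynomials with constant term $\pm2$ (Theorem~\ref{T:tiles}). This closes the gap between the bounds of Zaitseva and Protasov \cite{ZP} and Dubickas \cite{Dub}. Reciprocal polynomials are outside the scope of the method, since $P/P^*$ is then constant, and no claim is made about Lehmer's problem.

\section{Factorization and integer coefficients}\label{S:factor}

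\begin{problem}[Counting problem]\label{Pr:count}
For fixed $T>\theta_0$, find the order of growth of $N(T,D)$ as $D\to\infty$.
\end{problem}

Let $P\in\Z[z]$ with $P(0)\ne0$. With products taken over the zeros of $P$, define
\begin{equation}\label{E:factor}
h_P(z)=\prod_{|\alpha|\le1}(1-\bar\alpha z)^{-1}\prod_{|\alpha|>1}(1-z/\alpha)^{-1},
\qquad u_P=h_PP,\qquad v_P=h_PP^*.
\end{equation}
The functions $u_P$ and $v_P$ have real Taylor coefficients, and each is $\pm M(P)$ times a finite Blaschke product. When $P$ and $P^*$ have no common zero, $P/P^*=v_P^{-1}u_P$ is the Kre{\u\i}n--Langer factorization. In the norm of the Hardy space $H^2$,
\begin{equation}\label{E:norm}
\|u_P\|^2+\|v_P\|^2=2M(P)^2.
\end{equation}
Since $h_P(0)=1$, multiplication by $h_P$ acts on coefficients as a lower triangular Toeplitz matrix with unit diagonal. In particular, it preserves the first nonzero coefficient of any series.

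\begin{theorem}\label{T:count}
Let $T\ge1$. Consider the polynomials $P\in\Z[z]$ of degree at most $D$, with a given leading coefficient $q>0$, such that $P(0)\ne0$, $M(P)\le T$, and $P$ and $P^*$ have no common zero. Their number is at most the number of points $e\in\Z^{D+1}$ with $\sum e_j^2\le16T^4$. In particular,
\[
N(T,D)\le T\,(2D+3)^{16T^4}.
\]
\end{theorem}

The proof predicts each Taylor coefficient of $P/P^*$ from the earlier ones and records the errors. The errors are estimated as in Novikoff's convergence theorem for the perceptron \cite{Nov}.

\begin{proof}
Write $P/P^*=\sum s_j(P)z^j$. For two distinct polynomials $P,Q$ of the family, put
\[
W=PQ^*-P^*Q=P^*Q^*\,(P/P^*-Q/Q^*).
\]
If $W$ were zero, each of $P,Q$ would divide the other, which is impossible since they have the same leading coefficient. Also $z^{\deg P+\deg Q}W(1/z)=-W(z)$, so $W$ vanishes at the origin to order at most $D$. Hence $P$ is determined by $s_0(P),\dots,s_D(P)$.

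Regard $\xi_P=(u_P,v_P)$ as a vector in the real Hilbert space of pairs of $H^2$ functions with real coefficients. For $0\le j\le D$, divide the family into classes according to the values of $s_0,\dots,s_{j-1}$, and fix a representative of each class. Given $P$, let $Q$ represent its class, and define
\[
\ell_j(u,v)=\text{the coefficient of $z^j$ in } uv_Q-vu_Q.
\]
This functional depends only on $s_0(P),\dots,s_{j-1}(P)$. It is nonzero because $v_Q(0)=q$, and $\|\ell_j\|^2\le2T^2$ by \eqref{E:norm}. We have $u_Pv_Q-v_Pu_Q=h_Ph_QW$, and $W$ is divisible by $z^j$. Therefore $\ell_j(\xi_P)$ is the coefficient of $z^j$ in $W$:
\begin{equation}\label{E:integer}
\ell_j(\xi_P)=q^2\big(s_j(P)-s_j(Q)\big)\in\Z.
\end{equation}

Put $\zeta_0=0$, and let $\zeta_{j+1}$ be the orthogonal projection of $\zeta_j$ onto the hyperplane $\{\xi:\ell_j(\xi)=\ell_j(\xi_P)\}$. By \eqref{E:integer} and induction, $\zeta_j$ depends only on $s_0(P),\dots,s_{j-1}(P)$. With $\delta_j=\ell_j(\xi_P)-\ell_j(\zeta_j)$, we have
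\[
\|\xi_P-\zeta_{j+1}\|^2=\|\xi_P-\zeta_j\|^2-\delta_j^2/\|\ell_j\|^2,
\]
and so $\sum\delta_j^2\le 2T^2\|\xi_P\|^2\le4T^4$. Define the integers
\[
e_j=\ell_j(\xi_P)-\lfloor\ell_j(\zeta_j)+\tfrac12\rfloor .
\]
Since $|e_j-\delta_j|\le\frac12$, we have $|e_j|\le2|\delta_j|$, and hence $\sum e_j^2\le16T^4$. By \eqref{E:integer}, $s_j(P)$ can be recovered from $e_j$ and $s_0(P),\dots,s_{j-1}(P)$. Thus $P\mapsto(e_0,\dots,e_D)$ is one-to-one.

Each such vector is a sum of $\lfloor16T^4\rfloor$ vectors chosen from zero and the $2D+2$ signed unit vectors. Since $q\le M(P)\le T$, the last assertion follows.
\end{proof}

The theorem shows that $N(T,D)=e^{o(D)}$ even when $T$ grows, provided that $T=o(D^{1/4})$. Two special cases may be noted. A polynomial is {\bf expanding} if it has no zero in the closed unit disk.

\begin{corollary}
There are at most $(2D+3)^{16T^4}$ monic expanding integer polynomials of degree at most $D$ with $|P(0)|\le T$. The same bound holds for the number of Pisot numbers in $(1,T]$ whose degree is between $3$ and $D$.
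\end{corollary}

\begin{proof}
These polynomials, and the minimal polynomials of these Pisot numbers, satisfy the hypotheses of Theorem~\ref{T:count} with $q=1$.
\end{proof}

To find the exact order we need a description of the polynomials. Cantor \cite{Cantor} proved that an integer power series which is a quotient of two bounded analytic functions on the disk is rational. The next result is a uniform version of this theorem. It is obtained by applying the triangular transformation to a matrix whose rows and columns are not consecutive. The {\bf length} of a polynomial is the sum of the moduli of its coefficients.

\begin{theorem}\label{T:relation}
For each $K\ge1$ there is a number $L$ with the following property. Let $U,V\in\Z[[z]]$ and $h\in\C[[z]]$, with $h(0)=1$. Assume that $u=hU$ and $v=hV$ belong to $H^2$ and that $\|u\|^2+\|v\|^2\le K$. Then $AU+BV=0$ for some $A,B\in R_1$ of length at most $L$, not both zero.
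\end{theorem}

\begin{proof}
We may assume that $U$ and $V$ are not both zero. Put $w(j)=|u_j|^2+|v_j|^2$, where $u_j,v_j$ are the Taylor coefficients, and $w(j)=0$ for $j<0$. Regard $w$ as a measure on $\Z$, and set $\theta=1/(2K^3)$.

\medskip
\noindent{\it Claim: There is a nonempty set $\Omega\subset\Z$, of cardinality $n$ bounded in terms of $K$, such that $w(s-\Omega)\le\theta$ for all but at most $3n/2$ integers $s$.}

If $J\subset\Z$ has $m\ge1$ elements, the $t$-fold sumset $tJ$ has at most $(t+1)^m$ elements. It cannot grow by a factor greater than $3/2$ at every step. Hence there is a number $\beta(m)$, independent of $J$, such that some $\Omega=tJ$ satisfies
\[
|\Omega|\le\beta(m),\qquad |\Omega+J|\le\tfrac32|\Omega|.
\]
Let $w_1\ge w_2\ge\cdots$ be the decreasing rearrangement of $w$. Put $m_0=1$ and $m_{i+1}=m_i+\beta(m_i)$. For some $i\le K/\theta$, the sum of the $w_j$ with $m_i<j\le m_{i+1}$ is at most $\theta$. Let $J$ consist of points carrying the $m_i$ largest values of $w$, and choose $\Omega$ as above. If $s\notin\Omega+J$, then $s-\Omega$ is disjoint from $J$ and has at most $\beta(m_i)$ elements, so $w(s-\Omega)\le\theta$. This proves the claim.

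\medskip
Let $\Gamma$ be the additive group generated by the $2n$ Laurent series $z^jU$ and $z^jV$, $j\in\Omega$, and let $r$ be its rank. It has a basis $E_1,\dots,E_r$ whose lowest exponents satisfy $s_1<\dots<s_r$. To construct one, take the least exponent $s_1$ that occurs in $\Gamma$, choose $E_1$ with the least positive coefficient of $z^{s_1}$, and repeat in the subgroup on which this coefficient vanishes.

Let $Y$ be the $r\times2n$ integer matrix that expresses the generators in this basis. It has rank $r$. Let $X$ be the $r\times 2n$ matrix whose $i$-th row consists of the coefficients of $z^{s_i}$ in $z^ju$ and $z^jv$, $j\in\Omega$. Then $X=\Delta Y$, where $\Delta_{il}$ is the coefficient of $z^{s_i}$ in $hE_l$. The matrix $\Delta$ is lower triangular, and its diagonal entries are nonzero integers. By Hadamard's inequality,
\begin{equation}\label{E:hadamard}
1\le\det YY^*\le\det XX^*\le\prod_{i=1}^r w(s_i-\Omega)\le K^r.
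\end{equation}
If $r=2n$, the claim bounds the product by $K^{3n/2}\theta^{n/2}<1$, which is impossible. So $r<2n$. By Cramer's rule, the kernel of $Y$ contains a nonzero vector whose nonzero entries are $r\times r$ minors of $Y$, up to sign. These minors have modulus at most $K^n$, by \eqref{E:hadamard} and the Cauchy--Binet formula. This vector gives a relation $AU+BV=0$ with lengths at most $2nK^n$.
\end{proof}

\section{Specializations and the order of growth}\label{S:growth}

For $a\in\Z^n$ and $F\in R_n$, write $z^a=(z^{a_1},\dots,z^{a_n})$ and $F_a(z)=F(z^a)$. A statement holds for {\bf generic} $a$ if it holds outside a finite union of proper subspaces of $\Q^n$. We use two published results.

\begin{enumerate}
\item[$1^\circ$)] If $F\in R_n$ is nonzero and $\varepsilon>0$, then $|M(F_a)-M(F)|<\varepsilon$ for generic $a$.
\item[$2^\circ$)] If $F,G\in R_n$ are coprime over $\Q$, then for generic $a$ every common zero of $F_a$ and $G_a$ in $\C\setminus\{0\}$ is a root of unity.
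\end{enumerate}
The first is Lawton's theorem \cite{Lawton}. The second was conjectured by Schinzel and proved by Bombieri and Zannier; see \cite[Theorem 4.1]{BMZ} and \cite[Theorem 2.2]{ASZ}.

We call $C\in R_1$ {\bf cyclotomic} if it is a product of cyclotomic polynomials and a signed monomial. It is then reciprocal and $M(C)=1$. We call $F\in R_k$ {\bf admissible} if it is irreducible, nonreciprocal, and of dimension $k$. Every irreducible nonreciprocal polynomial can be made admissible by a monomial factor and an invertible monomial change of variables, after which the unused variables are dropped. The measure is unchanged.

For $\beta\in\R^k$, put $\partial_\beta=\sum\beta_jx_j\,\partial/\partial x_j$. If $F$ is admissible, then
\begin{equation}\label{E:rigid}
F\text{ divides }\partial_\beta F\text{ over }\C\quad\Longrightarrow\quad\beta=0.
\end{equation}
Indeed, comparison of Newton polytopes shows that the quotient is constant, so $\beta\cdot m$ is constant on the exponents $m$ of $F$.

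\begin{proposition}\label{P:degree}
For each admissible $F\in R_k$ there is an $\eta>0$ such that the following holds for generic $b\in\Z^k$. If $F_b=CP$, where $C$ is cyclotomic and $P\in\Z[z]$, then $\deg P\ge\eta|b|$.
\end{proposition}

\begin{proof}
On the part of $\T^k$ where $F\ne0$, define $\gamma(x)\in\R^k$ by $\beta\cdot\gamma=\operatorname{Re}(\partial_\beta F/F)$. For $|z|=1$ we have $b\cdot\gamma(z^b)=\operatorname{Re}(zF_b'/F_b)$ and
\[
\operatorname{Re}\frac{z}{z-\alpha}=\frac12+\frac{1-|\alpha|^2}{2|z-\alpha|^2}.
\]
The last term vanishes if $|\alpha|=1$, and otherwise its modulus has mean $\frac12$. Hence for some constant $c$,
\begin{equation}\label{E:variation}
\int_\T|b\cdot\gamma(z^b)-c|\,\frac{|dz|}{2\pi}\le\tfrac12\deg P.
\end{equation}

Suppose that $\beta\cdot\gamma$ is constant, and put $G=\partial_\beta F$. Then $G/F+\check G/\check F$ is constant. Since $F$ and $\check F$ are coprime, $F$ divides $G$, and $\beta=0$ by \eqref{E:rigid}. Thus $\gamma$ takes $k+1$ affinely independent values. By continuity, there are nonempty open sets $U_0,\dots,U_k\subset\T^k$ and $\eta_0>0$ such that
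\[
\max_i|\beta\cdot\gamma(x^{(i)})-c|\ge\eta_0|\beta|
\]
for all $\beta$, $c$, and $x^{(i)}\in U_i$. It follows that $|b\cdot\gamma-c|\ge\eta_0|b|$ throughout one of the $U_i$.

The indicator of each $U_i$ majorizes a trigonometric polynomial with positive mean. For generic $b$, that polynomial has the same mean along the curve $z^b$. The result now follows from \eqref{E:variation}.
\end{proof}

The descent to subspaces in the next proof is standard in the study of sparse polynomials; compare \cite{FGS} and \cite{Smyth18}.

\begin{proposition}\label{P:finite}
Suppose that a finite union $E(F)$ of proper subspaces of $\Q^k$ is assigned to each admissible $F\in R_k$, $k\ge1$. For each $T$ there is a finite set $\eF$ of admissible polynomials such that every $P\in\bigcup_D\eP(T,D)$ satisfies
\[
F_b=CP
\]
for some $F\in\eF$, some integer vector $b\notin E(F)$, and some cyclotomic $C$.
\end{proposition}

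\begin{proof}
Apply Theorem~\ref{T:relation} to \eqref{E:factor} with $K=2T^2$, and replace each monomial in the resulting relation by a separate variable. We obtain a finite set of pairs $(A,B)$ such that every $P$ satisfies
\begin{equation}\label{E:relation}
A_aP+B_aP^*=0,\qquad B_a\ne0,
\end{equation}
for one of these pairs and some $a$. We show by induction on $n$ that, for any fixed $A,B\in R_n$, finitely many $F$ account for all $P$ that satisfy \eqref{E:relation}.

If $n=0$, no nonreciprocal $P$ occurs. Let $n\ge1$. After cancelling common factors, we may assume that $A$ and $B$ are coprime. The vectors $a$ in a given proper subspace are covered by the inductive hypothesis, once a basis is chosen for the integer points of that subspace. So we may take $a$ to be generic.

Since $P$ does not divide $P^*$, it divides $F_a$ for some irreducible factor $F$ of $B$. By \eqref{E:relation}, $C=F_a/P$ divides $A_a$, and so its zeros in $\C\setminus\{0\}$ are roots of unity by $2^\circ$). The polynomial $F_a$ has the same coefficients as $F$ and is therefore primitive. Hence $C$ is cyclotomic. It follows that $F_a$, and with it $F$, is nonreciprocal. Making $F$ admissible replaces $a$ by its image $b$ under a surjective linear map, and $b\notin E(F)$ for generic $a$.
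\end{proof}

We can now solve Problem~\ref{Pr:count}. Let $k(T)$ be the supremum of the dimensions of the admissible polynomials with $M(F)\le T$. Define $k(T-)$ in the same way with $M(F)<T$.

\begin{theorem}\label{T:order}
Let $T>\theta_0$. Then $T^2-2<k(T)\le16T^4$, and there are positive constants $c_1,c_2$, depending on $T$, such that
\[
c_1D^{k(T-)}\le N(T,D)\le c_2D^{k(T)},\qquad D\ge3.
\]
The two exponents are equal for all but finitely many $T$ in any bounded interval.
\end{theorem}

\begin{proof}
We begin with the lower bound. Let $F\in R_k$ be admissible with $M(F)<T$. Call $a,a'\in\Z^k$ {\it linked} if $F_a$ and $F_{a'}$ have a common zero which is neither $0$ nor a root of unity. Call a subspace $W$ of $\Q^k\times\Q^k$ {\it large} if it projects onto both factors and contains a vector $(0,\beta)$ with $0\ne\beta\in\Z^k$.

\medskip
\noindent{\it Claim: The linked pairs in a large subspace $W$ lie in finitely many proper subspaces of $W$.}

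Let $G$ be the algebraic subtorus of $(\C^*)^k\times(\C^*)^k$ corresponding to $W$. The functions $F(x)$ and $F(x')$ restrict to nonzero Laurent polynomials on $G$. By $2^\circ$), it is enough to show that their zero sets in $G$ have no common irreducible component $Z$.

The zero set of $F(x)$ is invariant under the connected group of points $(1,t^\beta)$, and therefore so is such a component $Z$. The second projection of $G$ is a surjective homomorphism, so the image of $Z$ has dimension at least $k-1$. Its closure is thus a component of $\{F=0\}$ which is invariant under $t^\beta$. The components of $\{F=0\}$ are conjugate over $\Q$, so all of them are invariant. Then $\partial_\beta F$ vanishes on $\{F=0\}$, contrary to \eqref{E:rigid}. This proves the claim.

\medskip
Applying the claim repeatedly, we find that all linked pairs lie in finitely many subspaces $W_1,\dots,W_s$, none of which is large. Discard the vectors that lie in a projection of some $W_i$ which is not all of $\Q^k$. Each remaining $a$ is then linked to at most $s$ remaining vectors $a'$.

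For generic $a$, the polynomial $F_a$ is nonreciprocal, and $M(F_a)<T$ by $1^\circ$). It therefore has an irreducible nonreciprocal factor $P_a$ of measure less than $T$ and degree $O(|a|)$. If $P_a=P_{a'}$, then $a$ and $a'$ are linked. Hence $N(T,D)\ge c_1D^k$ for large $D$. After decreasing $c_1$, this holds for all $D\ge3$, since $z^3-z-1\in\eP(T,3)$.

Comparison with Theorem~\ref{T:count} gives $k\le16T^4$. Applying this with each $T'>T$ in place of $T$, we obtain $k(T)\le16T^4$. In particular, the nondecreasing function $k(T)$ has finitely many jumps in a bounded interval. For $k\ge2$, the polynomial $1+x_1+\dots+x_k$ is admissible, and its measure is at most its $L^2$ norm $\sqrt{k+1}$. Together with $k(T)\ge1$, this gives $k(T)>T^2-2$.

For the upper bound, choose $E(F)$ so that for $b\notin E(F)$ Proposition~\ref{P:degree} applies, and $M(F_b)>T$ whenever $M(F)>T$. If $F_b=CP$ as in Proposition~\ref{P:finite}, then $M(F_b)\le T$, so $F$ has at most $k(T)$ variables. The pair $(F,b)$ determines $P$, and $|b|=O(D)$. Hence $N(T,D)=O(D^{k(T)})$.
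\end{proof}

Boyd \cite[p.~461]{Boyd} asked whether the measure of an irreducible integer polynomial must tend to infinity with its dimension; see also \cite{Smyth18}. The bound on $k(T)$ answers this in the nonreciprocal case.

\begin{corollary}
If $F\in R_n$ is irreducible and nonreciprocal, then $M(F)\ge\frac12(\dim F)^{1/4}$.
\end{corollary}

The exponent cannot exceed $\frac12$. We have not determined its best value.

\section{Expanding polynomials and moment problems}\label{S:moment}

Let $t(d)$ be the number of monic expanding integer polynomials of degree $d$ with constant term $\pm2$. They are the characteristic polynomials of the dilations that generate two-digit self-affine attractors in $\R^d$, such as the twindragon. Zaitseva and Protasov \cite{ZP} showed that the polynomial determines the attractor up to affine equivalence, and they bounded $t(d)$ below by a multiple of $d^2$ and above by $2^{(1+o(1))d}$. Dubickas \cite{Dub} lowered the upper bound to $\exp(O(d^{2/3}\log^{4/3}d))$.

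\begin{problem}[Two-digit problem]\label{Pr:tiles}
Find the order of growth of $t(d)$.
\end{problem}

Let $\eM_d$ be the set of positive measures $\mu$ on $\T$ of total mass $3$, supported on exactly $d$ points, whose moments $c_j=\int\bar\zeta^j\,d\mu$ are all integers. The next statement is an integral version of the passage from coefficients to moments in \cite[Theorem 3.5]{ACDR}. A related correspondence, for interlacing cyclotomic polynomials, appears in McKee and Smyth \cite{MS}. We change signs so that $P(0)=2$, and write $\varepsilon=\pm1$ for the leading coefficient.

\begin{theorem}\label{T:equiv}
The formula
\begin{equation}\label{E:cayley}
\frac{P+\varepsilon P^*}{P-\varepsilon P^*}=3+2\sum_{j=1}^\infty c_jz^j
\end{equation}
defines a bijection between the polynomials counted by $t(d)$ and $\eM_d$.
\end{theorem}

\begin{proof}
The function $S=\varepsilon P^*/P$ is a Blaschke product of degree $d$ with $S(0)=\frac12$, and it determines $P$. The left side of \eqref{E:cayley} is $(1+S)/(1-S)$, whose Herglotz measure has mass $3$ and consists of $d$ atoms. The $c_j$ are integers because $P-\varepsilon P^*$ has constant term $1$.

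Conversely, let $\mu\in\eM_d$. By Fatou's lemma on rational integer power series, $1+\sum_{j\ge1}c_jz^j=A/B$ with coprime $A,B\in\Z[z]$ and $A(0)=B(0)=1$. The Blaschke product of degree $d$ associated with $\mu$ is $S=A/(A+B)$. It is real and does not vanish at the origin. Hence $P=A+B$ is expanding of degree $d$, and $A=\pm P^*$. Thus $P(0)=2$ and the leading coefficient of $P$ is $\pm1$.
\end{proof}

By a {\bf block} we mean a measure $|g|^2\sigma$, where $\sigma$ is the uniform probability measure on the solutions of $z^N=1$ or of $z^N=-1$, and $g$ is a sum of $K$ signed monomials whose exponents are distinct modulo $N$. A block has mass $K$ and integer moments. A member of $\eM_d$ is {\bf standard} if it is a sum of blocks. To show that most members are standard, we need a fact about functions on groups.

\begin{proposition}\label{P:block}
Let $c$ be a finitely supported, integer-valued, positive definite function on an abelian group, with $c(0)=K\in\{1,2,3\}$. Let $r$ be the rank of the group $G$ generated by its support. Then $r\le K-1$. If $r=K-1$, then in the group ring of $G$,
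\[
c=g\,\check g\,\chi,\qquad g=1\pm x^{v_1}\pm\dots\pm x^{v_r},
\]
where $v_1,\dots,v_r$ are linearly independent and $\chi$ is a real character of a finite subgroup, extended by zero.
\end{proposition}

\begin{proof}
By restricting to a subgroup, we may assume that $r\le3$. Choose $v_1,\dots,v_r$ in the support whose images in $G\otimes\R$ have a determinant of largest modulus. Use them as a basis, and let $\Lambda=\Z^r$ be the subgroup they generate. Any $r$ points of the support now have determinant of modulus at most $1$. In particular, all coordinates of such points lie in $[-1,1]$.

Let $m$ and $m'\ne\pm m$ be nonzero points of the support in $\Lambda$. They can be completed by some of the $v_i$ to a system of determinant $\pm1$, so they are distinct modulo $2$. The polynomial $\Phi(x)=\sum_{m\in\Lambda}c(m)x^m$ is nonnegative on $\T^r$. On $\{\pm1\}^r$ it equals $K+2\psi$, where $\psi$ contains one term from each pair $\pm m\ne0$. Since $\psi$ is integer-valued and $K\le3$, we have $\psi\ge-1$.

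Thus $1+\psi$ is a probability density on $\{\pm1\}^r$, under which each $x_i$ has the nonzero integer mean $c(v_i)$. It is therefore concentrated at a single point $\epsilon$. Consequently every nonzero class of $\Lambda$ modulo $2$ contains a point $m$ of the support, and $c(m)=\epsilon^m$.

If $r=3$, we may change the signs of the $v_i$ so that $(1,1,1)$ is in the support. The determinant condition excludes $(1,-1,0)$ and its permutations. So the support contains $(1,1,0)$, $(1,0,1)$, and $(0,1,1)$, whose determinant is $-2$. This contradiction shows that $r\le2$. When $r=2$, we change signs so that $(1,-1)$ is in the support. In every case
\[
\Phi=K-(r+1)+|g|^2,\qquad g=1+\epsilon_1x_1+\dots+\epsilon_rx_r.
\]
Since $g$ has a zero on $\T^r$ for $r=1,2$, we obtain $r\le K-1$.

Assume that $r=K-1$. For $y\in G$, put $\Phi_y(x)=\sum_{m\in\Lambda}c(y+m)x^m$. Positive definiteness on $\Lambda\cup(y+\Lambda)$ gives $|\Phi_y|\le\Phi=|g|^2$ on $\T^r$. Hence $\Phi_y$ and its first derivatives vanish at the zeros of $g$ on $\T^r$.

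\medskip
\noindent{\it Claim: If some coordinate of $y$ is not an integer, then $\Phi_y=0$. If $y$ is a torsion element, then $\Phi_y$ is a constant multiple of $\Phi$.}

The case $r=0$ is trivial. Substituting $\epsilon_ix_i$ for $x_i$, we may assume that all $\epsilon_i=1$. If $r=1$, then $\Phi_y$ has a double zero at $-1$. It has at most two consecutive exponents in the first case, and exponents in $\{-1,0,1\}$ in the second, so the claim follows.

Let $r=2$. The zeros of $g$ are $(\omega,\bar\omega)$ and $(\bar\omega,\omega)$, where $\omega=e^{2\pi i/3}$. Suppose, say, that the first coordinate of $y$ is not an integer. Up to a monomial, $\Phi_y=p_0(x_2)+x_1p_1(x_2)$ with $\deg p_0,\deg p_1\le2$. The vanishing of $\Phi_y$ and $\partial\Phi_y/\partial x_1$ gives $\Phi_y=(\alpha+\beta x_1)(1+x_2+x_2^2)$. The vanishing of $\partial\Phi_y/\partial x_2$ then gives $\alpha=\beta=0$.

If $y$ is a torsion element, the determinant condition with $(1,-1)$ excludes the exponents $\pm(1,1)$. With $x_0=1$ and indices modulo $3$,
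\[
\Phi_y=\lambda+\sum_{j=0}^2\big(\alpha_jx_j/x_{j+1}+\beta_jx_{j+1}/x_j\big),
\]
where the coefficients are real. At the point $x_j=\omega^j$, the derivatives give $(\alpha_j-\alpha_{j-1})\bar\omega=(\beta_j-\beta_{j-1})\omega$ for $j=1,2$. So $\alpha_j=\alpha$ and $\beta_j=\beta$ do not depend on $j$. The value there is $\lambda+3\alpha\bar\omega+3\beta\omega=0$, whence $\alpha=\beta=\lambda/3$. This proves the claim.

\medskip
It follows that $c=g\check g\chi$, where $\chi$ is the restriction of $c/K$ to the torsion subgroup. The values of $\chi$ are $0$ and $\pm1$, since $\Phi_y=\chi(y)\Phi$ has integer coefficients and $|\Phi_y|\le\Phi$. A positive definite function with these values and $\chi(0)=1$ is a character of a subgroup, extended by zero.
\end{proof}

We also use the idempotent theorem \cite[Chapter 3]{Rudin} in the following form.
\begin{enumerate}
\item[$3^\circ$)] If the Fourier transform of a measure on $\T^k$ is integer-valued, then it is a finite integer combination of indicators of cosets of subgroups of $\Z^k$.
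\end{enumerate}

\begin{theorem}\label{T:standard}
All but $O(D^2)$ members of $\eM_1\cup\dots\cup\eM_D$ are standard.
\end{theorem}

\begin{proof}
The corresponding polynomials $P$ are irreducible and nonreciprocal, and have measure $2$, as in Proposition~\ref{P:example}. Choose $E(F)$ so that three conditions hold for $b\notin E(F)$: Proposition~\ref{P:degree} applies, the exponents of $F$ have distinct scalar products with $b$, and $M(F_b)\ne2$ unless $M(F)=2$. Write $F_b=CP$ as in Proposition~\ref{P:finite}, with $F\in R_k$. The cases $k\le2$ give $O(D^2)$ polynomials. We assume that $k\ge3$ and show that the member of $\eM_d$ attached to $P$ is standard.

We have $M(F)=2$, and the lowest and highest coefficients of $F_b$ are $\pm2$ and $\pm1$. Multiply $F$ by a signed monomial, and choose a signed monomial multiple $F^\sharp$ of $\check F$, so that $F-2$ and $F^\sharp-1$ contain only monomials $x^m$ with $m\cdot b>0$. There is a formal expansion
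\begin{equation}\label{E:several}
\frac{F+F^\sharp}{F-F^\sharp}=3+2\sum_{m\cdot b>0}c(m)x^m
\end{equation}
with integer coefficients and finitely many terms for each value of $m\cdot b$. Extend $c$ to an even function on $\Z^k$, with $c(0)=3$ and $c(m)=0$ for all other $m$ orthogonal to $b$. Put $C_j(x)=\sum_{m\cdot b=j}c(m)x^m$. Substituting $x=z^b$ in \eqref{E:several} gives \eqref{E:cayley}, so
\begin{equation}\label{E:push}
c_j=\sum_{m\cdot b=j}c(m).
\end{equation}

\medskip
\noindent{\it Claim $1$: The function $c$ is positive definite, and its support spans $\Q^k$.}

For $x\in\T^k$, the polynomial $z\mapsto F(z^bx)$ has constant term $2$ and hence measure at least $2$. The geometric mean of these measures over $x$ is $M(F)=2$. So for almost every $x$ this polynomial has no zero in the open disk, and $(F^\sharp/F)(z^bx)$ is a Blaschke product. By \eqref{E:several}, the sequence $C_j(x)$ is then positive definite. Given a finitely supported family $(\xi_m)$, put $\eta_j(x)=\sum_{m\cdot b=j}\xi_mx^m$. Then
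\[
\sum_{m,m'}c(m-m')\,\xi_{m'}\bar\xi_m=\int_{\T^k}\sum_{i,j}C_{i-j}\,\eta_j\bar\eta_i\ge0.
\]
If the support of $c$ is orthogonal to $\beta$, then $\partial_\beta$ annihilates \eqref{E:several} and hence $F^\sharp/F$. So $F$ divides $\partial_\beta F$, and $\beta=0$ by \eqref{E:rigid}.

\medskip
\noindent{\it Claim $2$: We have $c=\sum c_V$, a finite sum over distinct subspaces $V\subset\Q^k$ of dimension $0$ or $1$. Each $c_V$ is nonzero, integer-valued, and positive definite, and it is a finitely supported function on $\Z^k/\Lambda_V$ for some subgroup $\Lambda_V$ that spans $V$.}

Apply $3^\circ$) to the positive measure $\nu$ with transform $c$, and group the terms according to the span $V$ of the subgroup. Let $\Lambda_V$ be the intersection of the subgroups with span $V$, and discard the sums $c_V$ that vanish. Each $c_V$ is the transform of a measure $\nu_V$ which is absolutely continuous with respect to Haar measure on the annihilator of $\Lambda_V$. These Haar measures are mutually singular, so each $\nu_V$ is positive.

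If $\dim V\ge2$, choose a nonzero $m\in\Lambda_V$ orthogonal to $b$. Then $x^m=1$ on the support of $\nu_V$, so the image of $\nu$ under $x\mapsto x^m$ has an atom. But $c(jm)=0$ for $j\ne0$, so this image is a multiple of Lebesgue measure. This proves Claim 2.

\medskip
The positive integers $c_V(0)$ have sum $3$. By Proposition~\ref{P:block}, the support of $c_V$ spans a space of dimension at most $c_V(0)-1+\dim V$. Since $k\ge3$, Claim 1 forces $k=3$. Moreover, every $V$ is a line, equality holds in each of these bounds, and the supports of different $c_V$ meet only at $0$. Thus $c_V=g\check g\chi$, where $g$ is a sum of $c_V(0)$ signed monomials and $\chi$ is a real character of a cyclic group $\Z e\subset V$.

No nonzero point of the support of $c_V$ is orthogonal to $b$. Hence $N=|e\cdot b|$ is positive, and the exponents of $g_b$ are distinct modulo $N$. The contribution of $c_V$ to \eqref{E:push} is therefore the moment sequence of a block $|g_b|^2\sigma$.
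\end{proof}

Problem~\ref{Pr:tiles} is now reduced to counting standard measures.

\begin{theorem}\label{T:tiles}
There are absolute constants $c_1,c_2>0$ such that
\begin{enumerate}
\item[(a)] $c_1d^2\le t(d)\le c_2d^2\log\log(3d)$ for all $d\ge1$;
\item[(b)] $t(1)+\dots+t(D)\le c_2D^3$ for all $D\ge1$;
\item[(c)] $t(d)\ge c_1d^2\log\log d$ for infinitely many $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorems~\ref{T:equiv} and~\ref{T:standard}, for the upper bounds it is enough to count the standard members of $\eM_d$. There are three cases. The choices of signs contribute a bounded factor, and so do the numbers $e,e_i,e_{ij}\in\{0,1\}$ below. We use the fact that an intersection of cosets of finite subgroups of $\T$ is either empty or has as many points as the greatest common divisor of their orders.

\noindent Case (i): $\mu=|1\pm z^a\pm z^b|^2\sigma$, with $0<a<b<N$.

At a zero of the trinomial on $\T$, the terms $\pm z^a$ and $\pm z^b$ are the two primitive cube roots of unity. Hence $d=N-2e\delta$, where $\delta=\gcd(a,b,N)$. So $\delta$ divides $d$ and $N\le3d$. Given $\delta$ and $e$, there are at most $(3d/\delta)^2$ pairs $(a,b)$. The total is $O(d^2)$.

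\noindent Case (ii): $\mu=|1\pm z^a|^2\sigma_1+\sigma_2$, with $0<a<N_1$.

The binomial vanishes on at most half of the support of $\sigma_1$, so $N_1\le2d$; also $N_2\le d$. Write $\delta=\gcd(a,N_1,N_2)$, $\gcd(a,N_1)=\delta q$, and $\gcd(N_1,N_2)=\delta q'$. Then $q$ and $q'$ are coprime, and
\[
d=N_1+N_2-\delta(e_1q+e_2q'-e_3).
\]
It follows that $q'$ divides $d/\delta+e_1q-e_3$, a positive integer not exceeding $2d$. Given $\delta,q,q'$ and the $e_i$, there are at most $4d^2/(\delta^2q^2q')$ pairs $(N_1,a)$, and $N_2$ is then determined. The sum of the reciprocals of the divisors of $n$ is $O(\log\log3n)$, so the total is $O(d^2\log\log3d)$.

\noindent Case (iii): $\mu=\sigma_1+\sigma_2+\sigma_3$.

Here all $N_i\le d$. Write $\delta=\gcd(N_1,N_2,N_3)$ and $\gcd(N_i,N_j)=\delta q_{ij}$, numbered so that $q_{12}$ is the largest. The $q_{ij}$ are pairwise coprime, and
\[
d=N_1+N_2+N_3-\delta\Big(\sum_{i<j}e_{ij}q_{ij}-e\Big).
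\]
Given $\delta$, the $q_{ij}$, the $e_{ij}$, and $e$, there are at most $d^2/(\delta^2q_{12}^2q_{13}q_{23})$ pairs $(N_1,N_2)$, and $N_3$ is then determined. Since $q_{13},q_{23}\le q_{12}$, the total is $O(d^2)$.

This proves the upper bound in (a). In each case $\mu$ is given by signs and three positive integers not exceeding $3d$, and (b) follows.

For the lower bound in (a), take $\mu=|1+z^a+z^b|^2\sigma$ on the $d$-th roots of unity, where $0<2a<b<d/2$ and $3\nmid a+b$. The trinomial has no zero on $\T$, since $z^a=\omega^{\pm1}$ and $z^b=\omega^{\mp1}$ would give $\omega^{a+b}=1$. So $\mu\in\eM_d$. Its nonzero moments with index in $(0,d/2)$ occur at $a<b-a<b$, and so different pairs give different measures. This proves the bound for large $d$, and $z^d+2$ covers the remaining values.

For (c), let $\Pi$ be the product of the odd primes up to a large number $y$, and put $d=\Pi^2$. For each divisor $q$ of $\Pi$, set $n=d/q+1$. Choose $n_1$ coprime to $n$ with $n/2<n_1<n-1$, put $N_1=qn_1$ and $N_2=q(n-n_1)$, and choose $0<a<N_1/2$. Let
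\[
\mu=|1+z^a|^2\sigma_1+\sigma_2,
\]
where $\sigma_i$ is carried by the $N_i$-th roots of unity. Since $n$ is even, $N_1$ is odd, and $1+z^a$ does not vanish on the support of $\sigma_1$. Thus $\mu$ has $N_1+N_2-q=d$ atoms. Its support determines $N_1$ and $N_2$, because $N_2<N_1$ and $N_2\nmid N_1$, and $\mu$ then determines $a$. As $N_1>d/2$, we obtain
\[
t(d)\ge\frac{d-1}{4}\sum_{q\mid\Pi}\Big(\tfrac12\varphi(d/q+1)-1\Big),
\]
where $\varphi$ is Euler's function. Every odd prime factor of $n=d/q+1$ exceeds $y$, and there are $O(y)$ of them because $\log d=O(y)$. Hence $\varphi(n)/n$ is bounded below by a positive absolute constant, while $n>\Pi$. Finally, by Mertens' theorem,
\[
\sum_{q\mid\Pi}\frac1q=\prod_{3\le p\le y}\Big(1+\frac1p\Big)
\]
is at least a constant multiple of $\log y$, and hence of $\log\log d$. This proves (c).
\end{proof}

\begin{corollary}
The number of affine equivalence classes of two-digit attractors in $\R^d$, in the sense of \cite{ZP}, is $O(d^2\log\log d)$.
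\end{corollary}

\noindent 2020 Mathematics Subject Classification: Primary 11R06, 11C08; Secondary 47A57, 42A70, 52C22.

\end{document}
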